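\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\NN{\mathbb{N}}
\newcommand\sB{\mathscr{B}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sH{\mathscr{H}}
\newcommand\sI{\mathscr{I}}
\newcommand\sM{\mathscr{M}}
\newcommand\sO{\mathscr{O}}
\newcommand\sQ{\mathscr{Q}}
\newcommand\sR{\mathscr{R}}
\newcommand\sT{\mathscr{T}}
\newcommand\sY{\mathscr{Y}}
\newcommand\fg{\mathfrak{g}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\Real{\operatorname{Re}}
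\newcommand\Imag{\operatorname{Im}}

\begin{document}

\title[Discreteness of the Yang--Mills energy spectrum]{Discreteness of the Yang--Mills energy spectrum over real analytic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energies of Yang--Mills connections over a closed, real analytic Riemannian four-manifold form a closed and discrete set, for every compact structure group. This includes the round four-sphere. The result follows from a gradient inequality of Kurdyka--{\L}ojasiewicz type that holds for all connections with energy near a given level, with no restriction on bubbling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian four-manifold, $G$ a compact Lie group with an invariant inner product on its Lie algebra $\fg$, and $P$ a smooth principal $G$-bundle over $M$. The \emph{Yang--Mills energy} of a connection $A$ on $P$ and its $L^2$ gradient are
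\[
\sE(A):=\frac12\int_M|F_A|^2\,d\vol_g,\qquad \sM(A):=d_A^*F_A .
\]
The connection is \emph{Yang--Mills} if $\sM(A)=0$. The set of energies of such connections is the \emph{energy spectrum}. Our main result is the following.

\begin{mainthm}[Discreteness of the energy spectrum]
\label{main:discrete}
Let $(M,g)$ be a closed, real analytic Riemannian four-manifold, $G$ a compact Lie group, and $P$ a smooth principal $G$-bundle over $M$. For every $E<\infty$, the energy takes only finitely many values on the set of Yang--Mills connections on $P$ with $\sE(A)\le E$.
\end{mainthm}

\begin{rmk}[Metrics covered by Theorem \ref{main:discrete}]
The theorem applies to the round sphere, and hence to finite-energy Yang--Mills connections on $\RR^4$ by \cite{UhlRem}. It also applies to every Einstein metric \cite{DeTurckKazdan}. We make no assertion about metrics that are only smooth.
\end{rmk}

We deduce Theorem \ref{main:discrete} from a stronger statement, which concerns all connections.

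\begin{mainthm}[Gradient inequality near an energy level]
\label{main:gradient}
Assume the hypotheses of Theorem \ref{main:discrete} and let $E\geq0$. Then there are a constant $\sigma>0$ and a continuous function $\psi:(0,\sigma)\to(0,\infty)$ with $\int_0^\sigma\psi<\infty$ such that every smooth connection $A$ on $P$ with $0<|\sE(A)-E|<\sigma$ obeys
\begin{equation}
\label{eq:main}
\psi\big(|\sE(A)-E|\big)\,\|\sM(A)\|_{L^2(M)}\ge1 .
\end{equation}
\end{mainthm}

The {\L}ojasiewicz--Simon inequality \cite{Simon} has this form with $\psi(t)=Ct^{-\theta}$, but it requires $A$ to be close to a fixed critical point. Theorem \ref{main:gradient} has no such hypothesis. We do not show that $\psi$ can be taken to be a power. Integrability is enough for the usual application to the gradient flow $\partial_tA=-\sM(A)$, whose solutions exist for all time by a theorem of Waldron \cite{WaldronLong}.

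\begin{maincor}[Convergence of the Yang--Mills flow]
\label{main:flow}
Assume the hypotheses of Theorem \ref{main:discrete} and let $A(t)$, $t\ge0$, be a smooth solution of the Yang--Mills flow on $P$. Then $\int_0^\infty\|\partial_tA\|_{L^2(M)}\,dt<\infty$. There are a finite set $\Sigma\subset M$ and a Yang--Mills connection $A_\infty$ on $P|_{M\setminus\Sigma}$ such that $A(t)\to A_\infty$ in $L^2(M)$ and in $C^\infty_{\mathrm{loc}}(M\setminus\Sigma)$ as $t\to\infty$.
\end{maincor}

Our starting point is the relative energy gap theorem of Feehan \cite{FeehanRelative}. It says that a harmonic map from a closed surface into a closed analytic manifold has the same energy as every harmonic map sufficiently close to it in $W^{1,2}$. The question behind that theorem is whether the critical values of an analytic, conformally invariant energy remain isolated when closeness is lost through bubbling. For harmonic spheres this was conjectured by Simon and Lin \cite{Lin,RupflinLow}. Gradient inequalities near special bubble trees in dimension two are due to Malchiodi, Rupflin, and Sharp \cite{MRS} and to Rupflin \cite{RupflinSimple,RupflinLow}. Here we answer the question for the Yang--Mills energy; we do not treat harmonic maps.

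In dimensions two and three there is no bubbling, and discreteness of the Yang--Mills spectrum was observed by R{\aa}de \cite{Rade}. In dimension four the energy of an instanton is topological, but non-minimal solutions exist even on $S^4$ \cite{SSU}. Gap theorems near the minimal energy, under hypotheses on the metric, may be found in \cite{FeehanGap,GKS}. Discreteness for all smooth metrics is asserted in the preprint \cite{FeehanDiscrete}, which we do not use. Waldron and Yin \cite{WaldronYin} nevertheless record the problem as open in 2026, even for $S^4$. They prove discreteness below $16\pi^2$, in their normalization, for the trivial $\mathrm{SU}(2)$-bundle over $S^4$, by finding obstructions to bubbling; see also Gauvrit \cite{Gauvrit}. For earlier results on convergence of the four-dimensional flow, see \cite{DW,FeehanFlow,WaldronInstantons}.

Our proof does not exclude any bubble tree. Near an arbitrary tree, we reduce the energy to a function of finitely many variables, among which are the lengths $T_i$ of the necks. This function need not be analytic in the scales $e^{-T_i}$. Its asymptotic expansions may contain powers of $T_i$, and we do not know that they converge. We show that they obey bounds of Gevrey type, and that such bounds can take the place of convergence.

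\subsection{Outline of the article}
In Section \ref{sec:tame} we prove a gradient inequality for a class of functions of finitely many variables. In Section \ref{sec:neck} we show that solutions of elliptic systems on long cylinders give rise to functions in that class. Section \ref{sec:reduction} contains the finite-dimensional reduction, and Section \ref{sec:proofs} completes the proofs.

In Sections \ref{sec:tame} and \ref{sec:reduction} we fix an arbitrary non-principal ultrafilter on $\NN$. Limits and bounds for sequences indexed by $n$ refer to it, and \emph{almost all $n$} means all $n$ in some member of it. Thus every sequence in a compact space converges.

\section{Gradient inequality for functions with exponential asymptotic expansions}
\label{sec:tame}

Banach spaces are real, analytic maps are extended to the complexifications, and holomorphic maps are required to be real at real points.

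\begin{defn}[Admissible function]
A germ $h$ at $+\infty$, with values in a Banach space $\sB$, is \emph{admissible} if it has a bounded holomorphic extension to a sector $\{|\arg T|<\theta,\ |T|>T_0\}$ and there are a constant $C$ and $\sB$-valued polynomials $P_k$, with $P_0=:\bar h$ constant, such that for all integers $k,N\ge1$,
\begin{align}
\label{eq:adm1}
\|P_k(T)\|&\le\big(Ck(1+|T|)\big)^{Ck}, && T\in\CC,\\
\label{eq:adm2}
\Big\|h(T)-\sum_{k=0}^NP_k(T)e^{-kT}\Big\|&\le (CN)^{CN}e^{-NT}, && T>T_0 .
\end{align}
\end{defn}

Let $r_N$ be the remainder in \eqref{eq:adm2}. After increasing $C$, it is bounded by $(CN)^{CN}$ on a closed subsector with real vertex and small half-angle $\theta'$. Apply the Phragm\'en--Lindel\"of principle to $r_N(T)\exp(N(1\pm i\cot\theta')T)$ in the two halves of that subsector. This gives
\begin{equation}
\label{eq:adm3}
\|r_N(T)\|\le(CN)^{CN}e^{-N(\Real T-C|\Imag T|)} .
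\end{equation}
Hence $T\mapsto h(T+\cdot)$ is admissible, with values in the bounded holomorphic functions on the unit disk. By Cauchy's estimate, $h'$ is admissible and $h'(T)=O(e^{-T/2})$.

\begin{thm}[Gradient inequality in finitely many variables]
\label{thm:finite}
Let $h_1,\dots,h_k$ be admissible, let $\Phi$ be a real-valued analytic function near $(0,\bar h_1,\dots,\bar h_k)\in\RR^m\times\sB_1\times\dots\times\sB_k$, and let $E$ be its value at that point. Set
\begin{equation}
\label{eq:f}
f(z,T):=\Phi\big(z,h_1(T_1),\dots,h_k(T_k)\big).
\end{equation}
Then there is a non-increasing integrable function $\varphi:(0,1)\to(0,\infty)$ such that
\[
\varphi(|f-E|)\Big(|\partial_zf|+\sum_ie^{T_i/8}|\partial_{T_i}f|\Big)\ge1
\]
whenever $|z|$ is small, all $T_i$ are large, and $f\ne E$.
\end{thm}

To prove this, we pass a connected analytic family through almost all points of a given sequence, in such a way that each relevant function vanishes on it either identically or nowhere.

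The use of complex domains to exclude flat terms goes back to Ilyashenko \cite{Ilyashenko}. Kaiser, Rolin, and Speissegger \cite{KRS} derived o-minimality from it for expansions without logarithms. Expansions at several scales on nested complex domains also underlie the preprint \cite{OpenAI} on limit cycles. Our way of adjoining one element at a time is modeled on valuation-theoretic arguments such as \cite{DMM}, and we lower multiplicities by a Tschirnhaus substitution as in \cite{BM}. We use no results from these five sources.

\subsection{Frames}

\begin{defn}[Frame]
A \emph{frame} consists of a sequence $(p_n)$ in $\RR^r$, a filter base of open subsets of $\CC^r$ called \emph{cells}, and, for every Banach space $\sB$, a set $\sO(\sB)$ of germs of $\sB$-valued holomorphic maps along this filter. With $\sO:=\sO(\RR)$, we require the following.
\begin{enumerate}
\item[(F0)] Each cell $U$ and its real part $U_\RR:=U\cap\RR^r$ are connected and contain almost all $p_n$.
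\item[(F1)] Each $f\in\sO(\sB)$ has a limit $\bar f\in\sB$ along the filter. Constants belong to $\sO(\sB)$. If $f_i\in\sO(\sB_i)$ and $\Phi$ is a $\sB$-valued analytic map near $(\bar f_1,\dots,\bar f_k)$, then $\Phi(f_1,\dots,f_k)\in\sO(\sB)$.
\item[(F2)] Each non-zero $f\in\sO(\sB)$ can be written as $cg$, where $c\in\sO$ has no zeros on some cell, $g\in\sO(\sB)$, and $\bar g\ne0$.
\item[(F3)] Elements of $\sO$ that are positive at real points have positive roots of all orders in $\sO$.
\end{enumerate}
\end{defn}

The \emph{trivial frame} has $r=0$ and $\sO(\sB)=\sB$. A frame on $\CC^{r'}$ \emph{extends} one on $\CC^r$ if the coordinate projection maps the new sequence to the old one, every old cell contains the image of a new cell, and pullback maps $\sO(\sB)$ into $\sO'(\sB)$.

By (F2), a non-zero element of $\sO$ has no zeros on some cell. So $\sO$ has a field of fractions $K$. We identify an element of $K$ with the sequence of its values at the points $p_n$, which determines it. If $a,b\in\sO$ are non-zero, then (F2) for the pair $(a,b)$ shows that $a/b\in\sO$ or $b/a\in\sO$. Hence $\sO$ consists of the elements of $K$ with bounded values, and $K(\sB):=\{cg:c\in K,\ g\in\sO(\sB)\}$ is a vector space over $K$.

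For real sequences, write $a\prec b$ if $a_n/b_n\to0$, and $a\asymp b$ if this ratio has a finite non-zero limit. For $a,b\in K$, the relation $a\prec b$ implies that $a/b\to0$ along the filter of complex cells.

\begin{defn}[Controlled frame]
Let $X\in K$ with $X\to+\infty$. The frame is \emph{controlled by $X$} if there is an integer $d\ge0$ with the following property. For every sufficiently small cell $U$ and every analytic function $f\not\equiv0$ on $U_\RR$, there is an analytic curve $\gamma:[s_0,\infty)\to U_\RR$ such that $f\circ\gamma\not\equiv0$ and, for each $s\geq s_0$,
\begin{enumerate}
\item[(i)] $\ell(s):=\log X(\gamma(s))\ge s$;
\item[(ii)] $\gamma$ extends to a holomorphic map from the disk $|s'-s|<\ell(s)^{-d}$ into $U$.
\end{enumerate}
\end{defn}

A frame controlled by $X$ is also controlled by every positive $X'\in K$ with $X\prec X'$.

\begin{lem}[Adjoining a sequence]
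\label{lem:A}
For every frame and real sequence $\xi$, there is an extension whose field $K'$ contains $\xi$, with the following properties.
\begin{enumerate}
\item[(a)] If the frame is controlled by $X$, so is the extension. If the frame is trivial and $\xi\to+\infty$, the extension is controlled by $\xi$.
\item[(b)] If $|\xi-\phi|\to\infty$ for all $\phi\in K$, then each element of $K'$ is $O(c|\xi|^N)$ for some $c\in K$ and $N\in\NN$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\xi\notin K$. Let $\sH(\sB)$ be the Banach space of power series $G(y)=\sum G_jy^j$ with $\sum2^j\|G_j\|<\infty$.

\emph{Case 1: for some $\phi\in K$, the sequence $w=|\xi-\phi|$ is not $\asymp$ to any element of $K$.} Take $\omega=\log w$ as a new coordinate, so that all rational powers of $w=e^\omega$ are defined. The new cells are
\[
\{(z,\omega):z\in U,\ |\rho_1(z)|<|e^\omega|<|\rho_2(z)|\}.
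\]
Here $\rho_1\prec w\prec\rho_2$ are non-negative elements of $K\cup\{\infty\}$, and $U$ is an old cell on which $|\rho_1|<|\rho_2|$. Call a monomial $cw^q$, with $c\in K$ and $q\ne0$ rational, \emph{small} if its values tend to zero. By (F3) it then tends to zero along the new filter. Let $\sO'(\sB)$ consist of the germs $\Phi(g,u_1,\dots,u_k)$, where $g$ belongs to some $\sO(\sB')$, the $u_i$ are small monomials, and $\Phi$ is analytic near $(\bar g,0)$. Then (F0) and (F1) hold.

Up to factors in $\sO$, the $u_i$ are powers of two small monomials $u=cw^{1/l}$ and $v=c'w^{-1/l}$, either of which may be zero. Note that $uv\in\sO$. Multiply $u$ and $v$ by a large constant, expand $\Phi$, and collect the powers of $uv$. This writes the given germ as
\[
f=G(u)+v\,\tilde G(v),\qquad G,\tilde G\in\sO(\sH(\sB)).
\]
If $G\ne0$, then (F2) gives $G=c_0H$ with $\bar H_\nu\ne0$ for some $\nu$. The terms of $G(u)$ of degree at least $\nu$ add up to $c_0u^\nu$ times a germ with non-zero limit. Apply (F2) to the coefficients of the remaining terms, and treat $\tilde G$ in the same way. Then $f$ is a finite sum of terms $c_qw^qg_q$, with distinct $q$, $c_qw^q\in\sO'\setminus\{0\}$, and $\bar g_q\ne0$.

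By the hypothesis of this case and (F3), the ratio of any two of these monomials is small or has small inverse. Factoring out the largest one proves (F2). Every non-zero element of $K'$ is therefore of the form $cw^q$ times a unit of $\sO'$. This gives (F3), and also (b), since $1\le w\le|\xi|+|\phi|$ under the hypothesis of (b).

\emph{Case 2: for each $\phi\in K$, the sequence $\xi-\phi$ is $\asymp$ to an element of $K$.} Take $\xi$ as a new coordinate. Call $u=(\xi-\phi)/\rho$, with $\phi,\rho\in K$, a \emph{parameter} if its values tend to zero. By hypothesis, every $\xi-\phi$ has the form $\rho(1+u)$ for a parameter $u$. Any two parameters can be ordered so that $u=a+bu'$ with $a,b\in\sO$ and $\bar a=0$. The new cells are the sets $\{z\in U,\ |u|<\eps\}$, and $\sO'(\sB)$ consists of the germs $\Phi(g,u)$. Again (F0) and (F1) hold.

After rescaling $u$, a non-zero germ can be written as $cG(u)$, with $c\in\sO\setminus\{0\}$, $G\in\sO(\sH(\sB))$, and $\bar G\ne0$. Let $\nu$ be the order of vanishing of $\bar G$ at $0$. We claim that if $\nu>0$, there is another such representation with smaller order.

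Choose a functional $\lambda\in\sB^*$ with $\lambda(\bar G_\nu)\ne0$. The implicit function theorem and (F1) give $a\in\sO$ with $\bar a=0$ and $\lambda(G^{(\nu-1)}(a))=0$. Write $u-a=b(1+u')$, where $u'$ is a parameter and $b\in\sO\setminus\{0\}$ has $\bar b=0$. By (F2),
\[
G(a+by)=\sum_j\frac{G^{(j)}(a)}{j!}\,b^jy^j=c'H(y),\qquad \bar H\ne0 .
\]
Since $\bar G_\nu\neq0$, the quotient $b^\nu/c'$ is bounded. So $\bar H$ is a polynomial of degree at most $\nu$, its coefficient $\bar H_\nu$ is a multiple of $\bar G_\nu$, and $\lambda(\bar H_{\nu-1})=0$. Such a polynomial cannot equal $\bar H_\nu(y-1)^\nu$. It therefore vanishes to order less than $\nu$ at $y=1$, and $cc'H(1+u')$ is the required representation after rescaling $u'$.

We thus reach $\nu=0$, which proves (F2). Every element of $K'$ is an element of $K$ times a unit, so (F3) and (b) follow.

It remains to prove (a). Over a small old cell, any new cell contains a one-parameter family of graphs whose real points fill an open set. In Case 2 these are $\xi=\phi+\vartheta\rho$ with $|\vartheta|$ small. In Case 1 we may assume that $\rho_1\neq0$ or $\rho_2\neq\infty$. The graphs are then $\omega=\log(\vartheta\rho_1)$ or $\omega=\log(\vartheta\rho_2/2)$, with $1<\vartheta<2$ and any branch of the logarithm. A non-zero analytic function is not identically zero on one of these graphs. We lift to that graph a curve given by the old frame; in Case 1 the logarithm extends over each disk. For the trivial frame we are in Case 1 with $\phi=0$, and we use the curve $\omega=s$.
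\end{proof}

\begin{lem}[Adjoining an exponential scale]
\label{lem:B}
Suppose that a frame is controlled by $X$ and that
\begin{equation}
\label{eq:subexp}
\text{for all $c\in K$ and $\eps>0$, one has $|c|\le e^{\eps|X|}$ on some cell.}
\end{equation}
Then it has an extension controlled by $X$ with the following properties.
\begin{enumerate}
\item[(a)] The field $K'$ contains $e^{\alpha X}$ for all real $\alpha$, and each of its elements is $O(e^{NX})$ for some $N$.
\item[(b)] Let $T=\alpha X+W$, where $\alpha>0$, $W\prec X$, and both germs $W$ and $e^W$ lie in $K$. Then $h(T)\in\sO'(\sB)$ for each admissible $\sB$-valued $h$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: cells and curves.} We keep the same coordinates. For a small old cell $U$ and $0<\theta<\pi/4$, the component of $U\cap\{|\arg X|<\theta\}$ that contains $U_\RR$ is a new cell. Then (F0) holds.

Let $\gamma$ be a curve given by the old frame, in a cell on which $|X|$ is large. On the disk of radius $\ell(s)^{-d}$ about $s$, the function $\log X\circ\gamma$ has positive real part. The Schwarz lemma gives
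\begin{equation}
\label{eq:harnack}
|\log X(\gamma(s'))-\ell(s)|\le4/\ell(s)\qquad\text{for }|s'-s|\le\ell(s)^{-d-2}.
\end{equation}
So the control property holds for the new cells, with exponent $d+2$.

\emph{Step 2: the germs.} Put $x=\Real X$. Let $\sO'(\sB)$ consist of the germs $f$ that have an expansion $\sum_{\alpha\ge0}f_\alpha e^{-\alpha X}$ in the following sense. The set of exponents is finite in each bounded interval. We have $f_0\in\sO(\sB)$ and $f_\alpha\in K(\sB)$, and $f$ and all the $f_\alpha$ are holomorphic on a common new cell. Finally, for each $\eps>0$ there are $\delta>0$ and a new cell on which, for all real $N$ with $1\le N\le e^{\delta x}$,
\begin{equation}
\label{eq:expansion}
\sum_{0<\alpha\le N}\|f_\alpha\|e^{-\eps\alpha x}\le1,\qquad
\Big\|f-\sum_{\alpha\le N}f_\alpha e^{-\alpha X}\Big\|\le e^{-(1-\eps)Nx}.
\end{equation}
Since $\eps$ is arbitrary and $x\to\infty$, both right-hand sides can be multiplied by any positive constant without changing the definition. Such a germ tends to $\bar f_0$, and $\sO(\sB)\subset\sO'(\sB)$.

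In the situation of (b), take $f_{k\alpha}=P_k(T)e^{-kW}$. By \eqref{eq:adm1} and $W\prec X$, we have $\|f_{k\alpha}\|\le e^{\eps k\alpha x/2}$ for $1\le k\le e^{2\delta x}$, if $\delta$ and the cell are small. Together with \eqref{eq:adm3} at order $\lfloor N/\alpha\rfloor+1$, this gives \eqref{eq:expansion}. So (b) holds.

\emph{Step 3: proof of (F1).} Tuples of such germs have expansions, so it suffices to consider $\Phi(f)$. On a cell we have $\Phi(f_0+y)=\sum_m\Phi_m(f_0)(y,\dots,y)$, where the $m$-linear maps $\Phi_m(f_0)$ have norm at most $C^{m+1}$ and are germs of the old frame. Substituting the expansion of $f-f_0$ gives a series $\sum g_\beta e^{-\beta X}$. Each $g_\beta$ is a finite sum, belongs to the appropriate space $K(\sB')$, and is holomorphic on a cell independent of $\beta$.

If we substitute only the terms with $\alpha\le N$, we get a convergent series whose coefficients $g^N_\beta$ equal $g_\beta$ for $\beta\le N$. The first sum in \eqref{eq:expansion} can be made arbitrarily small, so on a small cell
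\[
\sum_{\beta>0}\|g_\beta^N\|e^{-\eps\beta x}\le\sum_{m\ge1}C^{m+1}\Big(\sum_{0<\alpha\le N}\|f_\alpha\|e^{-\eps\alpha x}\Big)^m\le1 .
\]
The terms with $\beta>N$ therefore contribute at most $e^{-(1-\eps)Nx}$. Since $\Phi$ is Lipschitz near $\bar f$, both bounds \eqref{eq:expansion} hold for $\Phi(f)$.

\emph{Step 4: a germ whose coefficients all vanish is zero.} The coefficients vanish on their common cell, which is connected. Taking $N=e^{\delta x}$, we get $\|f\|\le\exp(-e^{\delta x})$ on some cell. Suppose that $f\ne0$. Then there are a functional $\lambda$ of norm one and a curve as in Step 1, mapping the disks of \eqref{eq:harnack} into that cell, such that $F=\lambda\circ f\circ\gamma\not\equiv0$.

There are arbitrarily large $s$ for which $\ell:=\ell(s)=\max_{[s_0,s]}\ell$. Put $r=\ell^{-d-2}/4$. Then $F$ is holomorphic and $|F|\le1$ within distance $4r$ of $[s_0,s]$. By \eqref{eq:harnack},
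\[
\log|F|\le-\exp(\delta e^\ell/2)
\]
on the disk of radius $r$ about $s$. By the three circles theorem for the radii $r,2r,4r$, moving the center by at most $r$ along $[s_0,s]$ at worst halves this bound. Since $s\le\ell$, at most $5\ell^{d+3}$ moves reach any fixed $s_1\geq s_0$. Hence
\[
\log|F(s_1)|\le-2^{-5\ell^{d+3}}\exp(\delta e^\ell/2).
\]
Letting $s\to\infty$ gives $F(s_1)=0$ for all $s_1$, a contradiction.

\emph{Step 5: proof of (F2), (F3), and (a).} If $f\ne0$, there is a least $\alpha_0$ with $f_{\alpha_0}\ne0$. Write $f_{\alpha_0}=cg$ with $c\in K$, $g\in\sO(\sB)$, and $\bar g\ne0$. By \eqref{eq:subexp}, $ce^{-\alpha_0X}\in\sO'$. The quotient $f/(ce^{-\alpha_0X})$ has the expansion with coefficients $f_{\alpha_0+\beta}/c$. To see this, use \eqref{eq:expansion} at order $N+\alpha_0$ with a smaller $\eps$, the bound \eqref{eq:subexp} for $1/c$, and the fact that the positive exponents $\beta$ are bounded away from zero. The quotient tends to $\bar g$, which proves (F2). Every non-zero element of $K'$ is thus $ce^{\alpha X}$ times a unit, and (F3) and (a) follow.
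\end{proof}

\begin{prop}[A frame through a given sequence]
\label{prop:frame}
Let $T_1,\dots,T_k$ be real sequences tending to $+\infty$, let $h_1,\dots,h_k$ be admissible, and let $\xi_1,\dots,\xi_m$ be arbitrary real sequences. Then there is a frame with $T_i,\xi_l\in K$ and $h_i(T_i)\in\sO(\sB_i)$ for all $i$ and $l$.
\end{prop}

\begin{proof}
The real span of the $T_i$, modulo bounded sequences, has a basis $1\prec X_1\prec\dots\prec X_q$ of positive sequences. This follows by elimination: if $a\asymp b$, then $a-\alpha b\prec b$ for some real $\alpha$. We are free to change each $X_j$ by a bounded sequence.

We construct successive extensions of the trivial frame. The $j$-th is controlled by $X_j$, and each element of its field $K_j$ is $O(e^{NX_j})$ for some $N$. If $X_j-\phi$ is bounded for some $\phi\in K_{j-1}$, replace $X_j$ by $\phi$. Otherwise adjoin $X_j$ by Lemma \ref{lem:A}. In either case the frame is controlled by $X_j$, and each element of its field is $O(e^{NX_{j-1}}X_j^N)$ for some $N$, where $X_0:=0$. So \eqref{eq:subexp} holds for $X_j$, and Lemma \ref{lem:B} gives the $j$-th frame.

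Write $T_i=T_i^0+b_i$, where $T_i^0$ is a real linear combination of $1,X_1,\dots,X_q$ and $b_i\to0$. The last $X_j$ that occurs in $T_i^0$ has a positive coefficient. By Lemma \ref{lem:B}(b), $h_i(T_i^0+\cdot)$ is a germ of the $j$-th frame, with values in the bounded holomorphic functions on the disk. Now adjoin the $b_i$ and $\xi_l$ by Lemma \ref{lem:A}. Evaluation at a point of the disk is an analytic map, so $h_i(T_i)\in\sO(\sB_i)$ by (F1).
\end{proof}

\subsection{Proof of the gradient inequality in finitely many variables}
We use two published results on o-minimal structures.

\begin{thm}[Criterion for o-minimality]
\label{thm:Lion}
(Lion \cite{Lion}.) For each $q$, let $\mathfrak F_q$ be an algebra of real analytic functions on $\RR^q$ containing the affine functions. Suppose that this family is closed under partial differentiation, composition on the right with affine maps, and inversion of nowhere vanishing functions. Suppose also that every system of $q$ equations in $\mathfrak F_q$ has finitely many non-degenerate solutions. Then all these functions are definable in an o-minimal expansion of the real field.
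\end{thm}

\begin{thm}[Gradient inequality for definable functions]
\label{thm:Kurdyka}
(Kurdyka \cite[Theorem 1]{Kurdyka}.) Let $F$ be a positive $C^1$ function on a bounded open subset of $\RR^q$, definable in an o-minimal structure. Then there are $\rho>0$ and a positive, strictly increasing, definable $C^1$ function $\Psi$ such that $\Psi'(F)|\nabla F|\ge1$ wherever $F<\rho$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Choose $\delta$ small and $T_*$ large. Substituting
\[
z_l=\frac{2\delta w_l}{1+w_l^2},\qquad T_i=T_*+w_{m+i}^2
\]
in $f$ gives an analytic function $\tilde f$ on $\RR^{m+k}$. Let $\mathfrak F$ be the family generated by $\tilde f$ and $w\mapsto e^{-w^2}$ under the operations in Theorem \ref{thm:Lion}. Each member of $\mathfrak F_q$ is a quotient, with nowhere vanishing denominator, of polynomials in $w\in\RR^q$ and in finitely many functions
\begin{equation}
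\label{eq:generators}
\Phi'\big(z(w),h'_1(T_1(w)),\dots,h'_{k'}(T_{k'}(w))\big).
\end{equation}
Here $z(w)$ and $T_i(w)$ are rational without real poles, each $h_i'$ is a derivative of some order of one of the $h_j$ or of $e^{-T}$, and $\Phi'$ is analytic near the closure of the set of its arguments.

Suppose that a system in $\mathfrak F_q$ has a sequence $w_n$ of distinct isolated solutions. Apply Proposition \ref{prop:frame} to the coordinates of $w_n$ and to those sequences $T_i(w_n)$ occurring in the system that tend to infinity. We obtain $\mathbf w\in K^q$ with values $w_n$. The germs $z(\mathbf w)$ and the remaining $T_i(\mathbf w)$ are bounded, so they lie in $\sO$. By (F1), the functions \eqref{eq:generators} composed with $\mathbf w$ lie in $\sO$.

The equations composed with $\mathbf w$ are therefore elements of $K$ that vanish at almost all $p_n$. They vanish identically on some cell $U$. Then $\mathbf w(U_\RR)$ is a connected set of solutions containing infinitely many $w_n$, which is impossible.

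By Theorem \ref{thm:Lion}, $f$ is definable in an o-minimal structure as a function of $z$ and $\mu_i=e^{-T_i/8}$, on the bounded set $|z_l|<\delta$, $0<\mu_i<e^{-T_*/8}$. Apply Theorem \ref{thm:Kurdyka} to $|f-E|$ on the set where $f\ne E$. The function $\Psi'$ is integrable near $0$, and it is monotone there because it is definable. So near $0$ it is bounded by a non-increasing integrable function. Since $|\partial_{\mu_i}f|=8e^{T_i/8}|\partial_{T_i}f|$, the theorem follows.
\end{proof}

\section{Asymptotic expansion for solutions on long cylinders}
\label{sec:neck}

Let $Z_T=[0,T]\times S^3$ and $H^m=W^{m,2}$. Functions take values in a fixed finite-dimensional vector space. We write $j^mu$ for the list of derivatives of $u$ of order at most $m$, with respect to $\partial_t$ and a frame on $S^3$. Put
\[
\|u\|_*:=\sup_t\|u\|_{H^2([t,t+1]\times S^3)} .
\]
On a unit segment, and on $S^3$, multiplication is bounded $H^2\times H^2\to H^1$ and $H^1\times H^1\to L^2$.

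Let $\Delta\ge0$ be the Laplacian of $S^3$. The eigenvalues of $\Lambda:=(1+\Delta)^{1/2}$ are the \emph{positive integers}. We study the equation
\begin{equation}
\label{eq:neck}
Lu=\sQ(b,e^{-t};u),\qquad L:=\partial_t^2-\Lambda^2,
\end{equation}
and the functional $\sI$, where
\begin{align*}
\sQ(b,\xi;u)&=\xi\,q_1(j^2u)+q_2(u,j^1u)+q_3(u,u,u),\\
\sI(u)&=\int_{Z_T}q_0(w,w),\qquad w=(j^1u,u\otimes u).
\end{align*}
The $q_i$ are pointwise multilinear. Their coefficients are bounded holomorphic functions of $(b,\xi)$ with values in $C^\infty(S^3)$. Here $b$ is a finite-dimensional parameter with $|b|<b_0$, we allow $|\xi|<2$, and $\xi=e^{-t}$ in $\sI$.

Set $u^\pm:=\frac12(u\mp\Lambda^{-1}\partial_tu)$. The \emph{data} of $u\in H^2(Z_T)$ are
\[
x=(x^+,x^-):=(u^+(0),u^-(T))\in H^{3/2}(S^3)^2 .
\]
To compare different lengths, fix a smooth function $\beta:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. For $T'$ near $T\ge6$, we identify $Z_T$ with $Z_{T'}$ by
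\begin{equation}
\label{eq:stretch}
t\mapsto t+(T'-T)\beta(t/T).
\end{equation}

\begin{prop}[Dependence on the length of the cylinder]
\label{prop:neck}
There are constants $0<\eps<\eps_1$, depending only on bounds for $q_2$ and $q_3$, for which the following holds if the coefficients of $q_1$ are bounded by $\eps$. For $T\ge1$ and $\|x\|<\eps$, equation \eqref{eq:neck} has a unique solution $u=u(b,x,T)$ with data $x$ and $\|u\|_*\le\eps_1$. It is holomorphic in $(b,x)$ and has the following properties, with $C$ independent of $T$.
\begin{enumerate}
\item[(a)] $\|u\|_{H^2([t,t+1]\times S^3)}\le C\big(e^{-t/2}\|x^+\|+e^{-(T-t)/2}\|x^-\|\big)$.
\item[(b)] If $\tilde u$ has data $x$, $\|\tilde u\|_*\le\eps_1$, and $L\tilde u=\sQ(b,e^{-t};\tilde u)+f$, then
\[
\|e^{t/2}(\tilde u-u)\|_{H^2(Z_T)}\le C\|e^{t/2}f\|_{L^2(Z_T)} .
\]
\item[(c)] Under the identification \eqref{eq:stretch}, $\|\partial_Tu\|_{H^2(Z_T)}\le Ce^{-T/8}$.
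\item[(d)] Let $h(T)$ be the map
\[
(b,x)\mapsto\big(u|_{[0,2]\times S^3},\ u|_{[T-2,T]\times S^3},\ \sI(u)\big)\in H^2(Z_2)^2\times\RR .
\]
Then $h$ is admissible, with values in the Banach space of bounded holomorphic maps on $\{|b|<b_0,\ \|x\|<\eps\}$.
\end{enumerate}
\end{prop}

The expansions used for (d) are of the kind familiar from analytic surgery \cite{MazzeoMelrose}. We have to control how their constants depend on the order.

\begin{proof}
\emph{Step 1: existence and holomorphic extension.} The solution of $Lu=f$ with data $x$ is
\begin{equation}
\label{eq:green}
u(t)=e^{-t\Lambda}x^++e^{-(T-t)\Lambda}x^--\frac12\int_0^T\Lambda^{-1}e^{-|t-t'|\Lambda}f(t')\,dt' .
\end{equation}
Let $\varpi(t)>0$ be a weight with $|(\log\varpi)'|\le1/2$. Young's inequality on each eigenspace of $\Lambda$ gives
\begin{equation}
\label{eq:linear}
\|\varpi j^2u\|_{L^2}\le C\big(\|\varpi f\|_{L^2}+\varpi(0)\|x^+\|+\varpi(T)\|x^-\|\big).
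\end{equation}
On each unit segment, $\sQ:H^2\to L^2$ has Lipschitz constant at most $C\eps_1$ on the ball of radius $\eps_1$. Use the weights $e^{-|t-t_1|/2}$ and the contraction principle, choosing first $\eps_1$ and then $\eps$ small. This gives existence with $\|u\|_*\le\eps_1/4$, uniqueness, holomorphic dependence, and (a). The weight $e^{t/2}$ gives (b).

Now pull back the equation on $Z_{T'}$ by \eqref{eq:stretch}. This replaces $\partial_t$ by $(1+(T'/T-1)\beta')^{-1}\partial_t$ and $e^{-t}$ by $e^{-t-(T'-T)\beta}$. For small $\theta$, the same contraction argument applies to all complex $T'$ with $|T'-T|<\theta T$. So $h$ has a bounded holomorphic extension to the union of these disks, which contains a sector.

The $T'$-derivatives of the coefficients vanish on the first third of $Z_T$, are bounded on the middle third, and are $O(e^{-T/3})$ on the last third. By (a), $u$ has norm $O(e^{-T/6})$ on the middle third. Differentiating the equation and applying \eqref{eq:linear} proves (c).

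\emph{Step 2: spaces of expansions.} Let $N$ be a large integer, and put
\[
\kappa=N+\tfrac12,\qquad D=N^5,\qquad s=T-t,\qquad \partial=\partial_t-\partial_s .
\]
Call a multilinear map \emph{moderate} if its norm is at most $N^C$, with $C$ independent of $N$. We norm vector-valued polynomials in one variable by their supremum on the complex disk of radius $D$. For polynomials in $(t,s)$ we use the supremum on $|t|+|s|\le D$. If $P$ has degree $d\le4N$, the maximum principle and Cauchy's estimate give
\begin{equation}
\label{eq:poly}
\|P(t,s)\|\le\max\Big\{1,\frac{|t|+|s|}{D}\Big\}^d\|P\|,\qquad\|\partial_tP\|+\|\partial_sP\|\le\frac{CN}{D}\|P\| .
\end{equation}
Note that $(1+t/D)^{4N}\le e^{t/4}$ for $t\geq0$. Also, expanding a polynomial in one variable into monomials costs a factor of at most $d+1$ in norm.

Let $\sD(\sB)$ be the space of sums
\[
\sum_{k=0}^Ne^{-kT}p_k(T)+e^{-\kappa T}r(T),
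\]
where $\deg p_k\le2k$ and $r$ is bounded on $[1,\infty)$. For $m=0,1,2$, let $\sY^m$ be the space of sums of terms of the following three types.
\begin{enumerate}
\item[(I)] $e^{-jt-ks}P(t,s)$ with $0\le j,k\le N$ and $j+k\geq1$. Here $P$ is a polynomial with values in $H^m(S^3)$, and $\deg_tP\le2j$, $\deg_sP\le2k$, $\deg P\le j+k-1$.
\item[(II)] $e^{-\kappa t-ks}R(s)(t)$ with $0\le k\le N$. Here $R$ is a polynomial of degree at most $2k$ with values in $H^m([0,\infty)\times S^3)$. We also allow the same terms with $t$ and $s$ exchanged.
\item[(III)] $e^{-\kappa T}r_T$, where $r_T$ is bounded in $H^m(Z_T)$ uniformly for $T\ge1$.
\end{enumerate}
These spaces are formal direct sums, normed by the sum of the norms of $p_k,r$ or of $P,R,r_T$. Let $\sY_0\subset\sY^0$ be the subspace defined by $\deg P\le j+k-2$ in (I). Evaluation $\sY^m\to H^m(Z_T)$ is moderate, uniformly in $T$. The following operations are moderate and commute with evaluation.

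\emph{Derivatives and traces.} By \eqref{eq:poly}, differentiation maps $\sY^m$ to $\sY^{m-1}$. The traces $u^\pm(0)$ and $u^\pm(T)$ map $\sY^2$ to $\sD(H^{3/2})$.

\emph{Products.} Multiplication maps $\sY^2\times\sY^2\to\sY^1$ and $\sY^1\times\sY^1\to\sY_0$, and multiplication by $e^{-t}$ maps $\sY^0\to\sY_0$. Indeed, exponents and degrees add. When an integer exponent exceeds $N$, we replace it by $\kappa$, and the term becomes one of type (II) or (III). The surplus decay is at least $e^{-t/2}$, or $e^{-s/2}$, and it absorbs the polynomial growth by \eqref{eq:poly}. Products with a term of type (III), and products of terms of type (II) from opposite ends, are of type (III). In the same way, bounded bilinear maps of Banach spaces act on the spaces $\sD$.

\emph{Integrals.} The pairing $\int_{Z_T}\langle w,w'\rangle$ maps $\sY^0\times\sY^0\to\sD(\RR)$. To see this, multiply and integrate over $S^3$. This gives scalar terms of the three types, with $\deg P\le j+k-2$, with $R$ uniformly locally integrable in $t$, and with $r_T$ bounded in $L^1$. For (I) with $j=k$, the integral is $e^{-kT}\int_0^TP(t,T-t)\,dt$. For (I) with $j\ne k$, it is
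\[
e^{-jT}W(T,0)-e^{-kT}W(0,T),\qquad W=(\partial+k-j)^{-1}P,
\]
where the inverse is given by a Neumann series. For (II), write $\int_0^T=\int_0^\infty-\int_T^\infty$ in $e^{-kT}\int_0^Te^{-(\kappa-k)t}R(T-t)(t)\,dt$. The first part is $e^{-kT}$ times a polynomial of degree at most $2k$, and the second is $O(N^Ce^{-\kappa T})$.

\emph{Step 3: the linear problem.} We claim that \eqref{eq:green} is represented by a moderate linear map $\sY_0\times\sD(H^{3/2})^2\to\sY^2$. We first find a particular solution of $Lu=f$, term by term.

For type (I), put $\mu=j-k$. We must solve $((\partial-\mu)^2-\Lambda^2)W=P$. On the complement of the eigenspace $\Lambda=|\mu|$, the operator $(\mu^2-\Lambda^2)^{-1}:L^2\to H^2$ has norm at most $CN^2$. By \eqref{eq:poly}, $\partial^2-2\mu\partial$ has norm at most $CN^2/D$. So a Neumann series gives $W$, without raising any degree.

On the eigenspace $\Lambda=|\mu|$ we have $\mu\ne0$, and the operator is $\partial(\partial-2\mu)$. Put $P_1=(\partial-2\mu)^{-1}P$. If $\mu>0$, take
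\[
W(t,s)=\int_0^tP_1(t-r,s+r)\,dr .
\]
Then $\|W\|\le D\|P_1\|$, $\deg_sW\le2k$, and $\deg W\le j+k-1\le2j$. If $\mu<0$, use the mirror image of this formula.

For type (II), $\mu=\kappa-k$ is a half-integer. By the Fourier transform, $(\partial_t-\mu)^2-\Lambda^2$ has an inverse $L^2(\RR\times S^3)\to H^2(\RR\times S^3)$ of norm at most $CN^2$. Extend $R$ by zero to $t<0$, treat the terms containing $\partial_s$ by a Neumann series as before, and restrict to $t\ge0$. For type (III), use \eqref{eq:linear}.

It remains to correct the data by adding homogeneous solutions $e^{-t\Lambda}x(T)$ and $e^{-s\Lambda}x(T)$ with $x\in\sD(H^{3/2})$. By symmetry we consider the first. The remainder of $x$ gives a term of type (III). A term $e^{-kT}p(T)$ gives
\[
e^{-(\Lambda+k)t-ks}p(t+s).
\]
Its components with $j:=\Lambda+k\le N$ are of type (I), because $\deg p\le2k\le j+k-1$. The other components add up to a term of type (II), because $\Lambda+k-\kappa\ge1/2$ on them. This proves the claim.

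\emph{Step 4: the nonlinear problem.} Moderate bounds give a contraction only for data of size $N^{-C}$. We reach that size by cutting off both ends of the cylinder. Put $\rho=N^{-C_1}$ and $t_0=-4\log\rho$, where $C_1$ is large and independent of $N$. Divide $Z_{T+2t_0}$ into pieces of lengths $t_0$, $T$, and $t_0$, and fix $(b,x)$.

On the first piece, solve \eqref{eq:neck} with data $(x^+,y)$, and put $\sR_1(y)=u^+(t_0)$. On the last piece, solve \eqref{eq:neck} with $\varsigma e^{-t}$ in place of $e^{-t}$ and with data $(y,x^-)$, and put $\sR_2(\varsigma,y)=u^-(0)$. These maps are holomorphic for $\|y\|,|\varsigma|<\rho$, and they do not depend on $T$. By (a), the $L^2$ norm of $\sQ$ on a unit segment at distance $r$ from the cut is at most $C(e^{-(t_0-r)}+\rho^2)$. Since $\Lambda\geq1$, formula \eqref{eq:green} gives
\begin{equation}
\label{eq:R}
\|\sR_1\|+\|\sR_2\|\le C(t_0e^{-t_0}+\rho^2)\le C\rho^2 .
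\end{equation}

A function $u$ on the middle piece joins these solutions to form an $H^2$ solution on $Z_{T+2t_0}$ if
\begin{gather*}
Lu=\sQ(b,\rho^4e^{-t};u),\\
u^+(0)=\sR_1(u^-(0)),\qquad u^-(T)=\sR_2(\rho^4e^{-T},u^+(T)).
\end{gather*}
By Steps 2 and 3, this is a fixed point problem in $\sY^2$. Here the coefficients of $\sQ$ and the maps $\sR_i$ are evaluated by substitution in their Taylor series. By \eqref{eq:R}, the $m$-linear Taylor coefficient of $\sR_i$ has norm at most $C\rho^2(e/\rho)^m$. So for large $C_1$ these series converge when $\|u\|_{\sY^2}<2\rho^{3/2}$. The fixed point map is holomorphic on that ball and is bounded there by $N^C\rho^2$, where the exponent $C$ does not depend on $C_1$. By Cauchy's estimate, it is a contraction of the ball of radius $\rho^{3/2}$ if $C_1$ is large.

The fixed point is holomorphic in $(b,x)$. By uniqueness, the joined solution is $u(b,x,T+2t_0)$. Its restrictions to the two end segments, and the contributions of the end pieces to $\sI$, are bounded holomorphic functions of $(\varsigma,y)$. We substitute in their Taylor series as before, and use Step 2 for the contribution of the middle piece to $\sI$. We conclude that, for all $N\ge N_0$ and $T\ge1$,
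\[
h(T+2t_0)=\sum_{k=0}^Ne^{-kT}p_k(T)+e^{-\kappa T}r(T),
\]
where $\deg p_k\le2k$ and the norms of $p_k$ and $r$ are at most $N^C$.

\emph{Step 5: proof of (d).} By uniqueness of asymptotic expansions, the polynomials $P_k(T):=e^{2kt_0}p_k(T-2t_0)$ do not depend on $N$. We have $e^{2t_0}=N^{8C_1}$. Taking $N=\max\{k,N_0\}$ gives \eqref{eq:adm1}. The bound on $r$ gives \eqref{eq:adm2} for $T\ge2t_0+1$. For smaller $T$, it follows from \eqref{eq:adm1} and the boundedness of $h$, since then $e^{NT}\le(CN)^{CN}$. The cases $N<N_0$ follow from the case $N=N_0$.
\end{proof}

\section{Finite-dimensional reduction near a bubble tree}
\label{sec:reduction}

We now assume the hypotheses of Theorem \ref{main:discrete}. Reductions of this general kind go back to Simon \cite{Simon} and, in the presence of bubbling, to Taubes \cite{Taubes}; compare also \cite{MRS}.

\begin{prop}[Reduction to finitely many variables]
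\label{prop:reduction}
Let $A_n$ be smooth connections on $P$ with $\sE(A_n)\to E$ and $\tau_n:=\|\sM(A_n)\|_{L^2(M)}\to0$. Then there are a function $f$ as in Theorem \ref{thm:finite}, a constant $C$, and points $(z_n,T_n)$ with $z_n\to0$ and $T_{n,i}\to\infty$ such that, at $(z_n,T_n)$ and for almost all $n$,
\begin{equation}
\label{eq:reduction}
|f-\sE(A_n)|\le C\tau_n^2,\qquad |\partial_zf|+\sum_ie^{T_i/8}|\partial_{T_i}f|\le C\tau_n .
\end{equation}
\end{prop}

The proof occupies this section. We regard $G$ as a group of matrices. We use the following standard consequences of the theorems of Uhlenbeck \cite{UhlLp,UhlRem}; see also \cite{DK,Wehrheim}. There is a constant $\eps_0>0$ with these properties.
\begin{enumerate}
\item[(U1)] A connection on a nearly Euclidean unit ball with $\int|F_A|^2\le\eps_0$ has a Coulomb gauge in which $\|A\|_{H^2(B_{1/2})}\le C(\|F_A\|_{L^2}+\|\sM(A)\|_{L^2})$.
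\item[(U2)] Suppose that the metrics converge smoothly, the energies are bounded, and $\sM(A_n)\to0$ in $L^2$. Call a point a \emph{concentration point} if it has mass at least $\eps_0$ for the limit of the measures $|F_{A_n}|^2d\vol$. On compact sets without concentration points, $A_n$ converges strongly in $H^2$, modulo bundle isomorphisms, to a smooth Yang--Mills connection.
\item[(U3)] A Yang--Mills connection on $\RR^4$ minus a finite set with $\int|F_A|^2<\eps_0$ is flat.
\end{enumerate}
In the proof of (U2), subsequences are needed only for weak compactness, so it holds for limits along the ultrafilter.

\subsection{Decomposition of the manifold}
A \emph{scale} is a sequence of balls $B(o_n,\rho_n)\subset M$ with $\rho_n\to0$. Write $v\le w$ if the balls of $v$ lie in a fixed dilate of the balls of $w$, and identify $v$ and $w$ if also $w\le v$. Add a largest element, the \emph{root}, which stands for $M$ itself with $\rho=1$.

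The scales above a given one are totally ordered. Any two scales have a least upper bound, their \emph{join}. It is the root if their centers have different limits, and is $B(o_n,\rho_n+\rho_n'+\operatorname{dist}(o_n,o'_n))$ otherwise. At each scale we can rescale and apply (U2). If $v<w$, the balls of $v$ shrink to a point in the rescaled coordinates of $w$, which we call the \emph{position} of $v$.

\begin{lem}[Bubble tree]
\label{lem:tree}
There is a finite rooted tree $\sT$ of scales with the following properties.
\begin{enumerate}
\item[(a)] The children of each vertex have distinct positions, and these include all its concentration points.
\item[(b)] Let $v$ have parent $v'$. For each $\eps>0$ there is $r_1>0$ such that, for almost all $n$, the energy of $A_n$ is less than $\eps$ on every annulus $B(o_v,2r)\setminus B(o_v,r)$ with $\rho_v/r_1\le r\le r_1\rho_{v'}$.
\end{enumerate}
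\end{lem}

\begin{proof}
Call a scale \emph{essential} if its limit connection is not flat. Given finitely many essential scales, (U3) provides disjoint regions, one for each, with $\int|F_{A_n}|^2\ge\eps_0/2$. So there are only finitely many essential scales. Let $\sT$ consist of these, the root, and their joins. Children have distinct positions because $\sT$ is closed under joins.

Consider a concentration point of any scale. Among the balls centered in a small closed neighborhood of it, choose one of least radius with $\int|F_{A_n}|^2=\eps_0/2$. These balls shrink to the point, and they define a scale with no concentration points. By (U2) that scale is essential. This proves (a).

If (b) failed, a diagonal choice of radii would give a scale $w$ centered at $o_v$, with $v<w<v'$ and with energy at least $\eps$ on the unit annulus. Either $w$ is essential, or it has a concentration point away from the origin. In the second case $w$ is the join of $v$ and an essential scale. In both cases $w\in\sT$, a contradiction.
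\end{proof}

At the position of each child of the root, choose an analytic chart with $g_{ij}(0)=\delta_{ij}$. We use it for that child and all its descendants, and put $R(o)=(g_{ij}(o))^{-1/2}$. The coordinates of a vertex $v$ are given by
\[
\iota_v(y)=o_v+\rho_vR(o_v)y,
\]
where $o_v=0$ and $\rho_v=1$ for the root. Let $p_v$ be the position of $v$ in the coordinates of its parent $v'$. Fix a small $r_0>0$, and parametrize centers and radii by
\[
o_v=\iota_{v'}(p_v+c_v),\qquad\rho_v=\rho_{v'}r_0^2e^{-T_v}.
\]
They are analytic functions of $b:=(c_v,e^{-T_v})_v$ near $0$, where $v$ runs over the vertices other than the root. Our sequence corresponds to values $b_n\to0$.

For each $b$ we cover $M$ by necks and thick pieces. The \emph{neck} of $v$ is the image of $Z_{T_v}$ under
\[
(t,\omega)\mapsto o_v+\rho_{v'}r_0e^{-t}R(o_v)\omega .
\]
The \emph{thick piece} $Y_v$ is the ball $|y|\le e^2/r_0$, or $M$ for the root, with the open balls $B(p_w,e^{-2}r_0)$ removed for the children $w$ of $v$. We embed it in $M$ by
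\[
y\mapsto\iota_v(y)+\sum_w\beta_w(y)\big\{o_w+\rho_vR(o_w)(y-p_w)-\iota_v(y)\big\},
\]
extended by the identity in the case of the root. Here the $\beta_w$ are cutoff functions with disjoint supports, equal to $1$ on $B(p_w,2r_0)$. The expression in braces is $\rho_v$ times an analytic function of $b$ that vanishes at $b=0$.

Let $Y$ be the disjoint union of the $Y_v$. The necks overlap $Y$ in the \emph{collars} $[0,2]\times S^3$ and $[T_v-2,T_v]\times S^3$, and the identifications of the collars with subsets of $Y$ do not depend on $b$. Each collar is bounded by an \emph{end sphere} of the neck, which is interior to $Y$, and by a component of $\partial Y$, which is interior to the neck. Let $g_b$ be the metric on $Y$ given by the pullback of $\rho_v^{-2}g$ on $Y_v$. Because $g$ is analytic, $g_b$ is analytic in $b$ near $0$, with values in each $C^k$.

On the neck of $v$, put $y=e^{-t}\omega$. Up to a constant factor, the metric in the coordinates $y$ is
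\[
R(o_v)\,g\big(o_v+\rho_{v'}r_0R(o_v)y\big)\,R(o_v).
\]
It is holomorphic in $(b,y)$, equals the identity at $y=0$, and differs from the identity by $O(r_0)$. Write a connection form as $A=e^tu_i\,dy^i$. The coframe $e^tdy^i$ does not depend on $t$, and we identify $A$ with the $\fg^4$-valued function $u$. We have
\[
\sum_i\partial_{y^i}^2(e^tu)=e^{3t}Lu,
\]
and the vector fields $e^{-t}\partial_{y^i}$ do not depend on $t$. So the equation
\begin{equation}
\label{eq:gaugefixed}
d_A^*F_A+dd^*A=0
\end{equation}
takes the form \eqref{eq:neck}. Here $q_1=O(r_0)$, while $q_2$ and $q_3$ are bounded independently of $r_0$. The energy on the neck has the form $\sI$. Thus Proposition \ref{prop:neck} applies for small $r_0$, and it gives admissible functions $h_v$.

\subsection{Choice of gauge}

\begin{lem}[Coulomb gauge on a neck]
\label{lem:gauge}
Let $\eps>0$. If $r_0$ is small enough, then for almost all $n$ each neck has an $H^3$ trivialization in which the form $u_n$ of $A_n$ obeys $\|u_n\|_*\le\eps$ and $d^*u_n=0$, and $u_n(\partial_t)$ is constant on each end sphere.
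\end{lem}

\begin{proof}
By Lemma \ref{lem:tree}(b), the energy is small on each segment of bounded length. Such a segment is simply connected, so by (U2) it has a trivialization in which the connection form is small in $H^2$. The transition functions between consecutive segments are $H^3$-close to constants. Remove these constants successively and interpolate on the overlaps. This gives a form $A$ on the whole neck with $\|A\|_*$ as small as we wish.

We seek a further gauge transformation $e^\chi k(t)$, where $\chi$ has mean zero on every sphere. Put $\alpha=k'k^{-1}$ and $A'=(e^\chi)^*A+\alpha\,dt$. The transformed form is $k^{-1}A'k$. It is coclosed precisely when
\[
d^*A'+[\alpha,\langle dt,A'\rangle]=0 .
\]
We also require that the mean-zero part of $A'(\partial_t)$ vanish on the end spheres, and that $\alpha(T)=0$. These conditions involve only $\chi$ and $\alpha$, so it does not matter that $k$ may move far from the identity.

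Multiply the equation by $-e^{-2t}$. At $A=0$, and for the Euclidean metric, its linearization is
\[
(\partial_t^2-2\partial_t-\Delta)\chi+(\alpha'-2\alpha),
\]
with Neumann conditions for $\chi$. On spherical harmonics of degree $l\ge1$, the homogeneous solutions are $e^{-lt}$ and $e^{(l+2)t}$. The equation $\alpha'-2\alpha=f$ is solved by $-\int_t^Te^{2(t-t')}f\,dt'$. So the linearization has an inverse bounded independently of $T\geq1$, in the uniformly local $H^3$ norm for $\chi$ and $H^2$ norm for $\alpha$. The inverse function theorem gives a small solution $(\chi,\alpha)$, and we find $k$ by solving $k'=\alpha k$.
\end{proof}

Fix $r_0$ so small that $\|u_n\|_*\le\eps_1$ and that the data $x_n$ of $u_n$ obey $\|x_n\|\le\eps/2$ on each neck, with the constants of Proposition \ref{prop:neck}. The form $u_n$ solves \eqref{eq:neck} up to an error $f_n$, and $\|e^tf_n\|_{L^2}\le C\tau_n$ by scaling. Proposition \ref{prop:neck}(b) gives
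\begin{equation}
\label{eq:neckclose}
\big\|e^{t/2}\big(u_n-u(b_n,x_n,T_n)\big)\big\|_{H^2}\le C\tau_n
\end{equation}
on every neck.

By (U2) and Lemma \ref{lem:tree}(a), the restrictions of $A_n$ to $Y$ converge in $H^2$, modulo bundle isomorphisms, to a smooth $g_0$-Yang--Mills connection $B$. By the local slice theorem we may write them as $B_n=B+a_n$, where $a_n\to0$ in
\[
\mathscr S:=\{a\in H^2(Y):d_B^*a=0,\ a(\nu)=0\text{ on }\partial Y\}.
\]
Here the adjoint and the normal $\nu$ are those of $g_0$.

Trivialize the bundle of $B$ over the collars. There $u_n=\gamma_n^*B_n$, that is,
\begin{equation}
\label{eq:transition}
d\gamma_n=\gamma_nu_n-B_n\gamma_n .
\end{equation}

\begin{lem}[Convergence of the matching data]
\label{lem:matching}
The data $x_n$ converge in $H^{3/2}$, and the $\gamma_n$ converge in $H^3$ to a smooth limit.
\end{lem}

\begin{proof}
By \eqref{eq:transition}, $\gamma_n$ is bounded in $H^3$. Since $d^*u_n=0$ and multiplication $H^2\times H^2\to H^1$ is compact, $d^*d\gamma_n$ converges in $H^1$. Since $u_n(\partial_t)$ is constant on the end spheres, $\partial_t\gamma_n$ converges there in $H^{3/2}$. Elliptic estimates show that, away from $\partial Y$, $\gamma_n$ converges in $H^3$ and its limit is smooth. Hence $u_n$ converges in $H^2$ near the end spheres, and so $x_n$ converges.

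By \eqref{eq:neckclose} and the convergence of $h_v(T)$ as $T\to\infty$, the $u_n$ now converge in $H^2$ on the whole collars. The limit is smooth near $\partial Y$, by interior estimates for \eqref{eq:neck}. Equation \eqref{eq:transition} completes the proof.
\end{proof}

Let $\bar x=\lim x_n$. Change the trivializations over the collars so that $\lim\gamma_n=1$. Then $\gamma_n=e^{\chi_n}$ with $\chi_n\to0$ in $H^3$.

\subsection{The finite-dimensional family}
Consider the Hilbert space of triples $\eta=(a,x,\chi)$, where $a\in\mathscr S$, $x$ is a collection of data for the necks, and $\chi$ is a $\fg$-valued $H^3$ function on the collars. Let $H=(H_v)$ vary near $\bar h=(\bar h_v)$ in the Banach spaces of Proposition \ref{prop:neck}(d). Let $\mathsf u$ be the connection form on the collars given by $H(b,\bar x+x)$. Using the metric $g_b$, define
\[
\Psi(\eta,b,H):=\Big(\sM(B+a),\ \ (e^\chi)^*(B+a)-\mathsf u,\ \ d^*\mathsf u,\ \ \mathsf u(\partial_t)^\perp\Big).
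\]
The first component lies in $L^2(Y)$. The second and third lie in $H^2$ and $H^1$ of the collars. The last is the mean-zero part of $\mathsf u(\partial_t)$, in $H^{3/2}$ of the end spheres. The map $\Psi$ is analytic near $(0,0,\bar h)$.

Put $\eta_n=(a_n,x_n-\bar x,\chi_n)$ and $H_n=(h_v(T_{n,v}))$. Then $\eta_n\to0$ and, by \eqref{eq:neckclose},
\begin{equation}
\label{eq:Psi}
\|\Psi(\eta_n,b_n,H_n)\|\le C\tau_n .
\end{equation}
In particular, $\Psi(0,0,\bar h)=0$.

\begin{lem}[The linearized matching problem]
The operator $\mathsf D=\partial_\eta\Psi(0,0,\bar h)$ has finite-dimensional kernel and closed range.
\end{lem}

\begin{proof}
Suppose that $\eta_j=(a_j,x_j,\chi_j)\to0$ weakly and $\mathsf D\eta_j\to0$ strongly. It suffices to show that $\eta_j\to0$ strongly. Let $\dot u_j$ be the variation of $\mathsf u$. It is a bounded linear function of $x_j$, and its data are $x_j$.

The first component and the slice condition form an elliptic system, so $a_j\to0$ in $H^2$ away from $\partial Y$. The second component gives
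\begin{equation}
\label{eq:linmatch}
a_j+d_B\chi_j-\dot u_j\to0\quad\text{in $H^2$ of the collars.}
\end{equation}
Apply $d^*$, and use the third component and the slice condition. Lower-order terms are compact, so $d^*d\chi_j\to0$ in $H^1$. By the fourth component, $\partial_t\chi_j\to0$ in $H^{3/2}$ on the end spheres. Thus $\chi_j\to0$ in $H^3$ away from $\partial Y$, and $\dot u_j\to0$ in $H^2$ there by \eqref{eq:linmatch}.

It follows that $x_j\to0$, and hence $\dot u_j\to0$ on the whole collars. Since $a_j(\nu)=0$, \eqref{eq:linmatch} gives $\partial_\nu\chi_j\to0$ in $H^{3/2}(\partial Y)$. So $\chi_j\to0$ in $H^3$, and finally $a_j\to0$ in $H^2$, on the whole collars.
\end{proof}

Let $\Pi$ be the orthogonal projection onto the range of $\mathsf D$. By the analytic implicit function theorem, the equation $\Pi\Psi=0$ has a unique small solution $\eta(\zeta,b,H)$ with prescribed orthogonal projection $\zeta$ onto $\ker\mathsf D$. This solution is analytic. Let $\zeta_n$ be the projection of $\eta_n$. Then \eqref{eq:Psi} gives
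\begin{equation}
\label{eq:etaclose}
\|\eta_n-\eta(\zeta_n,b_n,H_n)\|\le C\tau_n .
\end{equation}

Put $z=(\zeta,(c_v))$ and $H=(h_v(T_v))$, and let $(a,x,\chi)=\eta(\zeta,b,H)$. We define a connection $A(z,T)$ over $M$, on the bundle obtained by gluing the bundle of $B$ to the trivial bundles over the necks. Extend $\chi$ to $Y$ by a fixed bounded linear operator. Use $(e^\chi)^*(B+a)$ on $Y$ and $u(b,\bar x+x,T_v)$ on the necks, and interpolate between the two on the collars by a fixed cutoff function. Set
\[
f(z,T):=\sE(A(z,T)).
\]
This is the energy of $A(z,T)$ on $Y$, plus the values of $\sI$ on the necks, minus the energy of $\mathsf u$ on the collars. Each of these is analytic in $(\zeta,b,H)$. Since $h_v$ and $e^{-T}$ are admissible, $f$ has the form \eqref{eq:f}.

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Write $A=A(z_n,T_n)$. The gauges chosen above realize $A_n$ on the same bundle, as $(e^{\chi_n})^*B_n$ on $Y$ and $u_n$ on the necks. Choose a conformal metric $\hat g=\varrho^{-2}g$ that is uniformly equivalent, with bounded derivatives, to $g_0$ on $Y$ and to the product metric on the necks. Then $\varrho\le C$, so
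\[
\|\sM_{\hat g}(A_n)\|_{L^2(\hat g)}=\|\varrho\,\sM_g(A_n)\|_{L^2(g)}\le C\tau_n .
\]
In our gauges, $A_n$ is uniformly locally bounded in $H^2(\hat g)$. By \eqref{eq:neckclose}, \eqref{eq:etaclose}, and Cauchy's estimate for the dependence of $u$ on $x$,
\[
\|A-A_n\|_{H^2(\hat g)}\le C\tau_n .
\]
Consequently,
\begin{equation}
\label{eq:modelclose}
\|F_A-F_{A_n}\|_{L^2}+\|\sM_{\hat g}(A)\|_{L^2(\hat g)}\le C\tau_n .
\end{equation}
The energy is conformally invariant. Expanding it about $A_n$ and using $H^1\subset L^4$ gives the first bound in \eqref{eq:reduction}.

Now let $q$ be one of the coordinates of $(z,T)$. Put $\mu=e^{-T_v/8}$ if $q=T_v$, and $\mu=1$ otherwise. As $q$ varies, the thick pieces and necks move by diffeomorphisms $\Theta_q$ of $M$, starting from the identity. These are the identity in the coordinates of $Y$, and are given by \eqref{eq:stretch} on the necks. Let $V$ be their velocity field, and let $\dot A$ be the derivative of $\Theta_q^*A(z,T)$. Then
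\begin{equation}
\label{eq:variation}
\partial_qf=(\sM_{\hat g}(A),\dot A)_{L^2(\hat g)}+\int_M\langle S(F_A),\dot g\rangle\,d\vol_g .
\end{equation}
Here $S(F)$ is the stress-energy tensor, which is trace-free and quadratic in $F$, and $\dot g$ is the trace-free part of $\mathcal L_Vg$. We claim that
\begin{equation}
\label{eq:threebounds}
\|\dot A\|_{L^2(\hat g)}+\|V\|_{L^\infty(g)}+\big\||\dot g|\,(|F_A|+|F_{A_n}|)\big\|_{L^2(g)}\le C\mu .
\end{equation}

Suppose first that $q$ is a coordinate of $z$. The connections, the embeddings, and the conformal structures in our coordinates have uniformly bounded derivatives with respect to $(\zeta,b,H)$. This gives \eqref{eq:threebounds}.

Suppose next that $q=T_v$. The derivatives of $b$ and $H$ are $O(e^{-T_v/2})$, so only the stretching of the neck of $v$ needs attention. Its contribution to $\dot A$ is bounded by Proposition \ref{prop:neck}(c). Its contribution to $V$ vanishes for $t\le T_v/3$ and is $O(e^{-t})$ elsewhere. Its contribution to $\dot g$ is bounded on the middle third of the neck and is $O(e^{-T_v/3})$ elsewhere. On the middle third, both curvatures have $L^2$ norm $O(e^{-T_v/6})$, by Proposition \ref{prop:neck}(a) and \eqref{eq:neckclose}. This proves the claim.

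By \eqref{eq:modelclose} and \eqref{eq:threebounds}, the first term of \eqref{eq:variation} is $O(\mu\tau_n)$. So is the error made by replacing $F_A$ with $F_{A_n}$ in the second term. Finally, invariance of the energy under diffeomorphisms gives
\[
\Big|\int_M\langle S(F_{A_n}),\dot g\rangle\,d\vol_g\Big|=\big|(\sM(A_n),\iota_VF_{A_n})_{L^2(g)}\big|\le C\mu\tau_n .
\]
Hence $|\partial_qf|\le C\mu\tau_n$, which is the second bound in \eqref{eq:reduction}.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main:gradient}]
Put
\[
m_n:=\inf\big\{\|\sM(A)\|_{L^2}:2^{-n-1}\le|\sE(A)-E|<2^{-n}\big\}\in[0,\infty]
\]
and $\alpha_n:=\min\{1,2^{-n}/m_n\}$. We claim that $\sum\alpha_n<\infty$.

Suppose not. The sets $I\subset\NN$ with $\sum_I\alpha_n<\infty$ then form a proper ideal that contains the finite sets. Choose an ultrafilter containing none of them. For almost all $n$ we have $m_n\le2^{-n/2}$, because $\alpha_n$ is summable over the other indices. For these $n$, choose $A_n$ with
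\[
2^{-n-1}\le|\sE(A_n)-E|<2^{-n},\qquad\tau_n\le m_n+4^{-n}.
\]
Apply Proposition \ref{prop:reduction}. By \eqref{eq:reduction}, the limiting value of $f$ is $E$.

If $C\tau_n^2\ge2^{-n-2}$, then $1/\tau_n\le C'2^{n/2}$. Otherwise $|f(z_n,T_n)-E|\ge2^{-n-2}$, and Theorem \ref{thm:finite} with \eqref{eq:reduction} gives $C\tau_n\varphi(2^{-n-2})\ge1$. So for almost all $n$,
\[
\tau_n\ge2^{-n}/\beta_n,\qquad\beta_n:=C'\big(2^{-n/2}+2^{-n}\varphi(2^{-n-2})\big).
\]
The sequence $\beta_n$ is summable, because $\varphi$ is non-increasing and integrable. Hence $m_n\ge2^{-n}/(2\beta_n)$, and so $\alpha_n\le2\beta_n$, for almost all $n$. This contradicts the choice of the ultrafilter and proves the claim.

It follows that $m_n>0$ for all $n\ge n_0$, and that $\sum_{n\ge n_0}2^{-n}/m_n<\infty$. Put $\sigma=2^{-n_0}$. The step function equal to $1+1/m_n$ on $[2^{-n-1},2^{-n})$ is integrable on $(0,\sigma)$ and satisfies \eqref{eq:main}. Take $\psi$ to be a continuous integrable majorant of it.
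\end{proof}

\begin{proof}[Proof of Theorem \ref{main:discrete}]
A Yang--Mills connection cannot satisfy \eqref{eq:main}. So every point of $[0,\infty)$ has a punctured neighborhood that contains no critical values. Finitely many of the corresponding neighborhoods cover $[0,E]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:flow}]
The energy decreases to a limit $E$, with derivative $-\|\partial_tA\|_{L^2}^2$. If it reaches $E$, the flow is stationary from then on. Otherwise, \eqref{eq:main} gives for large $t$
\[
\|\partial_tA\|_{L^2}\le\psi(\sE(A)-E)\|\partial_tA\|_{L^2}^2=-\frac{d}{dt}\int_0^{\sE(A(t))-E}\psi .
\]
So the flow has finite length and converges in $L^2(M)$.

For each $\phi\in C^\infty(M)$,
\[
\Big|\frac{d}{dt}\int_M\phi|F_A|^2\,d\vol_g\Big|\le C_\phi\big(\|\partial_tA\|_{L^2}^2+\|F_A\|_{L^2}\|\partial_tA\|_{L^2}\big),
\]
and the right-hand side is integrable in time. Hence the measures $|F_{A(t)}|^2d\vol_g$ converge. Let $\Sigma$ be the finite set of points whose limiting mass is at least the constant in the $\eps$-regularity theorem for the flow \cite{Struwe,WaldronLong}. By that theorem, all covariant derivatives of $F_{A(t)}$ are bounded on compact subsets of $M\setminus\Sigma$, uniformly in $t$.

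Since $d_A^*\partial_tA=0$, the form $\partial_tA$ solves a linear heat equation whose zeroth-order coefficients are given by $F_A$ and the Ricci curvature. On compact subsets of $M\setminus\Sigma$, interior parabolic estimates give
\[
\sup|\nabla_A^k\partial_tA(t)|\le C_k\int_{t-1}^t\|\partial_tA\|_{L^2(M)}\,dt' .
\]
These bounds are integrable in $t$. By induction on $k$, $A(t)$ converges in $C^k_{\mathrm{loc}}(M\setminus\Sigma)$ for every $k$, and its limit is Yang--Mills.
\end{proof}

\end{document}
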